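\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\E{\mathbb{E}}
\def\g{\mathfrak{g}}\def\F{\mathcal{F}}\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\title{\bf Exponential decay of posterior correlations in two-dimensional non-abelian synchronization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
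We study the recovery of independent spins on the square lattice from noisy observations on its edges, in models with a compact connected semisimple symmetry group. We prove that the posterior correlations of non-invariant observables decay exponentially at every noise level, provided a single observation has Fisher information at most $I<\infty$. The correlation length is at most $e^{C(1+I)}$. For $SU(m)$ and $SO(m)$ spin glasses on the Nishimori line we prove a matching lower bound, so that the decay rate is $e^{-\Theta(\beta)}$ at large inverse temperature $\beta$. This establishes for these disordered models the mass generation that Polyakov predicted for non-abelian spin systems in the plane. The proof bounds a semiparametric information by shifting the prior in a least favourable direction.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\theta=(\theta_x:x\in\Z^2)$ be independent Haar distributed elements of a compact group $G\subset U(m)$, for instance $G=SO(3)$. Along each edge $(x,y)$ of the square lattice we observe
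\begin{equation}\label{eq:model}
Y_{xy}=\theta_x^{-1}Z_{xy}\theta_y,
\end{equation}
where the $Z_{xy}\in G$ are independent of each other and of $\theta$, with density proportional to $e^{\beta\re\tr z}$. Large $\beta$ means small noise. The synchronization problem asks how well the relative position $\theta_0^{-1}\theta_x$ of two distant spins can be estimated from all the observations.

Problems of this kind arise whenever orientations must be reconstructed from pairwise comparisons, as in cryo-electron microscopy and computer vision \cite{Singer,Hartley}. They also belong to statistical mechanics. The posterior distribution in \eqref{eq:model} is the Gibbs measure of a spin glass on the Nishimori line \cite{Nishimori,Iba,GS}, and the accuracy of the best estimator is a correlation function of that spin glass.

Synchronization on grids was studied by Abbe, Massouli\'e, Montanari, Sly and Srivastava \cite{AMMSS}. They showed that on $\Z^d$, $d\ge3$, and at small noise, arbitrarily distant spins can be compared better than by chance. Garban and Spencer \cite{GS} deduced continuous symmetry breaking for the associated spin glasses. In the plane, it is shown in \cite{AMMSS} that such recovery is possible for certain finite groups and impossible for $SO(2)$. The latter is a Mermin--Wagner phenomenon. Arguments of that type \cite{DS,MS,ISV} apply to any connected group, but they use one rotation axis at a time and give at best a power law. The Cram\'er--Rao bounds of Boumal, Singer, Absil and Blondel \cite{BSAB} are governed by the graph Laplacian, and on $\Z^2$ they are of order $\beta^{-1}\log|x|$. Exponential decay follows from comparisons with percolation \cite{AMMSS,PW,AB}, but only when the noise is large.

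One expects much more when $G$ is non-abelian. For planar spin systems without disorder, Polyakov \cite{Polyakov} predicted that a non-abelian symmetry forces exponential decay at every temperature, with a correlation length that is exponential in $\beta$. For \eqref{eq:model}, the corresponding statement is that no positive noise level, however small, allows information to travel beyond a finite distance. To our knowledge this question has remained open, and no decay faster than a power has been proved at small noise for any non-abelian group.

We answer it affirmatively. Theorem \ref{thm:decay} gives exponential decay for every compact connected semisimple symmetry group, every space of spins and every invariant observation scheme with bounded Fisher information. Theorem \ref{thm:glass} shows that in model \eqref{eq:model} the logarithm of the correlation length is of exact order $\beta$.

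Our starting point is the mechanism behind the semiparametric Bernstein--von Mises theorem of Giordano and Ray \cite{GR}, which builds on Castillo and Rousseau \cite{CR}. There the likelihood is locally a Dirichlet form, the least favourable direction for a functional solves a Poisson equation, and a shift in that direction is absorbed by the prior. We treat a slow rotation of the spins on the boundary of a square as the parameter of interest, and the interior spins as the nuisance. The prior is exactly invariant under local rotations. The least favourable way of rotating one small region is given by the truncated fundamental solution of the planar Poisson equation, which is also the classical Mermin--Wagner spin wave. The new step is to apply this shift to the \emph{score}. Since rotations do not commute, the shift turns the score itself, and this yields a Ward identity: when tested against the data, a score is indistinguishable from a product of two scores, one of which has small variance. The information $J$ therefore drops to order $J^2/\log r$ when the length scale is multiplied by $r^2$.

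Two further ingredients are borrowed. To pass from small information to exponential decay we use the information percolation method of Polyanskiy and Wu \cite{PW}; see also Abbe and Boix-Adser\`a \cite{AB}. The estimator behind the lower bound is built from Ba{\l}aban's gauge covariant block averages \cite{Balaban}. We prove the versions that we need.

\paragraph{Notation.} We write $\Lambda_n=\{x\in\Z^2:|x|_\infty\le n\}$. Edges are oriented as $e=(x,x+\mathbf e_i)$, $i=1,2$, and $(\nabla u)_{(x,y)}=u_y-u_x$. For $G$ compact and semisimple, its Lie algebra $\g$ carries the inner product $\langle\cdot,\cdot\rangle$ given by minus the Killing form, with norm $|\cdot|$. For an orthonormal basis $(T_i)$ of $\g$ and $A\in\g$ we then have
\begin{equation}\label{eq:casimir}
A=\sum_i[T_i,[A,T_i]],\qquad |[A,T_i]|\le|A|.
\end{equation}
The Haar probability measure is $dg$, the Hilbert--Schmidt norm of a matrix is $\|\cdot\|$, and $d_{TV}(P,P')=\sup_A|P(A)-P'(A)|$. Constants $C,c>0$ depend only on the group (and on its embedding in $U(m)$, when one is given) and may change from line to line.

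\section{Main results}

\subsection{Invariant edge observations and Bayesian inference}

The spins $\theta_x$, $x\in\Z^2$, are drawn independently from a prior $\pi$ on a standard Borel space $M$. Given $\theta$, the observations $Y_e$, $e=(x,y)$, are independent with jointly measurable densities $q(\cdot\,|\,\theta_x,\theta_y)$ relative to a $\sigma$-finite measure $\nu$ on a standard Borel space. We write $\E$ for expectation under the joint law of $(\theta,Y)$.

\begin{condition}\label{cond}
A compact connected semisimple Lie group $G$ acts measurably on $M$ and preserves $\pi$. For all $y,s,s'$, the following hold.
\begin{enumerate}
\item[(i)] $q(y|gs,gs')=q(y|s,s')$ for every $g\in G$.
\item[(ii)] The map $g\mapsto\sqrt{q(y|s,gs')}$ is continuously differentiable, and there is a constant $I<\infty$, not depending on $s,s'$, such that
\[
4\int\Big(\frac{d}{dt}\Big|_{t=0}\sqrt{q(y|s,e^{tA}s')}\Big)^2\nu(dy)\le I|A|^2,\qquad A\in\g .
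\]
\end{enumerate}
\end{condition}

Part (i) says that the data are blind to a common rotation of all spins. Part (ii) bounds the Fisher information of one observation about a relative rotation. The score of the edge $e=(x,y)$ is
\[
S_e(A)=\frac{d}{dt}\Big|_{t=0}\log q(Y_e|\theta_x,e^{tA}\theta_y),
\]
set to zero where $q$ vanishes. It is linear in $A$. Given $\theta$, the scores are independent and centred, with variances at most $I|A|^2$.

We measure correlations by allowing the statistician to see all the data and all the distant spins, that is, by conditioning on
\[
\F_n=\sigma\big(Y,\ \theta_x:|x|_\infty\ge n\big).
\]
Upper bounds in this setting apply a fortiori to the posterior on any subgraph, since discarding observations can only decrease the $L^2$-norm of a conditional expectation.

\subsection{A general exponential decay theorem}

A \emph{block} $B$ of side $\ell$ and corner $z\in\Z^2$ has vertices $V(B)=z+\{0,\dots,\ell\}^2$ and interior $z+\{1,\dots,\ell-1\}^2$. The remaining vertices form $\partial B$. Its edge set $E(B)$ consists of the $2\ell^2$ edges starting in $z+\{0,\dots,\ell-1\}^2$. Thus the blocks with corners in $\ell\Z^2$ partition the edges of the lattice, and interior vertices of $B$ meet only edges of $B$.

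For a boundary condition $b\in M^{\partial B}$, let $\E^b$ denote expectation when $\theta_{\partial B}=b$ and the interior spins are drawn from $\pi$. Let $P_B^b$ be the resulting law of $Y_B=(Y_e:e\in E(B))$. For $a\in\g^{E(B)}$ put $S_B(a)=\sum_{e\in E(B)}S_e(a_e)$ and $|a|_\infty=\max_e|a_e|$, and define
\[
J(\ell)=\sup_b\ \sup_{|a|_\infty\le1/\ell}\E^b\Big[\big(\E^b[S_B(a)\,|\,Y_B]\big)^2\Big].
\]
This is the largest Fisher information that $Y_B$ carries about a twist of total size one across the block, once the interior spins have been integrated out. Clearly $J(\ell)\le2I$. This bound does not improve with $\ell$, which reflects the scale invariance of the planar Dirichlet form. Our first result shows that the information is nevertheless lost.

\begin{theorem}[Loss of information]\label{thm:info}
Under Condition \ref{cond}, for all integers $\ell\ge1$ and $r\ge3$,
\begin{equation}\label{eq:recursion}
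J(r^2\ell)\le\frac{8J(\ell)}{r}+\frac{256(\dim G)^2J(\ell)^2}{\log r}.
\end{equation}
Consequently, for every $\eps\in(0,1)$ there is an $\ell$ with $J(\ell)\le\eps$ and $\log\ell\le C(1+I+\log(1/\eps))$.
\end{theorem}

\begin{theorem}[Exponential decay]\label{thm:decay}
Under Condition \ref{cond}, there is an integer $1\le\xi\le e^{C(1+I)}$, with $C$ depending only on $G$, such that the following holds for all $0\le k\le n$. If $\Psi(\theta)$ is square integrable, depends only on the spins in $\Lambda_k$ and satisfies $\int_G\Psi(g\theta)\,dg=0$, then
\[
\E\big|\E[\Psi(\theta)\,|\,\F_n]\big|^2\le\Big(2+\frac k\xi\Big)e^{2-(n-k)/\xi}\ \E|\Psi(\theta)|^2 .
\]
\end{theorem}

If $G$ acts transitively on $M$, the theorem applies to every centred square integrable function of $\theta_0$. The bound also gives almost sure exponential decay, because $\sum_ne^{n/(2\xi)}|\E[\Psi|\F_n]|^2$ has finite expectation.

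\begin{example}[Rotations with general noise]
Let $M=G$ and $Y_{xy}=\theta_x^{-1}\theta_yZ_{xy}$, where the $Z_{xy}$ have density $p$ with $\sqrt p\in C^1(G)$. Condition \ref{cond} holds with $I=4\int|\nabla\sqrt p|^2dg$. The density need not be conjugation invariant, and it may be supported in an arbitrarily small ball.
\end{example}

\begin{example}[Unit vectors]
Let $M=S^{m-1}$ and $G=SO(m)$ with $m\ge3$, and let $Y_{xy}=\sqrt\beta\,\theta_x\cdot\theta_y+N_{xy}$ with standard normal noise. Then $I\le C\beta$. The same holds on complex projective space, with $G=SU(m)$, $m\ge2$, and $|\theta_x^*\theta_y|^2$ in place of the inner product.
\end{example}

\begin{remark}[Role of the assumptions]
By \cite{AMMSS}, the conclusion fails in dimension three, and it fails in the plane for $G=\Z/2\Z$. Some regularity of the noise is also needed. If each edge reveals $\theta_x^{-1}\theta_y$ exactly with probability greater than $1/2$, then $\F_n$ determines $\theta_0$ with probability bounded away from zero, by percolation. For a general compact connected group, such as $U(m)$, the theorem can be applied to the action of the commutator subgroup.
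\end{remark}

\subsection{Spin glasses on the Nishimori line}

We return to model \eqref{eq:model} and set
\[
\varrho_\beta(n)=\E\big\|\E[\theta_0\,|\,\F_n]\big\|^2\in[0,m].
\]
This quantity has a standard physical meaning \cite{GS}. Let $\langle\cdot\rangle_n$ be the Gibbs measure on configurations $\sigma\in G^{\Lambda_n}$ that equal the identity on $\partial\Lambda_n$, with density proportional to
\[
\exp\Big(\beta\sum_{(x,y)}\re\tr(\sigma_x^*Z_{xy}\sigma_y)\Big).
\]
If $\theta'$ is drawn from the law of $\theta$ given $\F_n$, then Bayes' formula shows that $\sigma_x=\theta_x(\theta_x')^{-1}$ has this law. Hence $\langle\sigma_0\rangle_n=\theta_0\,\E[\theta_0|\F_n]^*$, and
\[
\varrho_\beta(n)=\E\|\langle\sigma_0\rangle_n\|^2=\E\tr\langle\sigma_0\rangle_n .
\]

\begin{theorem}[Order of the correlation length]\label{thm:glass}
Let $m\ge2$ and let $G\subset U(m)$ be a closed connected semisimple subgroup acting irreducibly on $\C^m$. There are $c,C,\beta_0>0$ such that for all $n\ge1$,
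\begin{align}
\varrho_\beta(n)&\le15\,m\exp\big(-n\,e^{-C(1+\beta)}\big)&&\text{for every }\beta>0,\label{eq:upper}\\
\varrho_\beta(n)&\ge\frac m2\exp\big(-n\,e^{-c\beta}\big)&&\text{for every }\beta\ge\beta_0.\label{eq:lower}
\end{align}
\end{theorem}

The theorem covers $SU(m)$ for $m\ge2$ and $SO(m)$ for $m\ge3$.

\begin{remark}[Two-point functions and estimation]
Conditioning first on $\F_{|x|_\infty}$ gives $\E\|\E[\theta_0^{-1}\theta_x|Y]\|^2\le\varrho_\beta(|x|_\infty)$. Therefore every $G$-valued estimator $\hat R=\hat R(Y)$ satisfies
\[
\E\|\hat R-\theta_0^{-1}\theta_x\|^2\ge2m-2\sqrt{m\,\varrho_\beta(|x|_\infty)},
\]
where $2m$ is the risk of a blind guess. In the same way, the spin glass with free boundary conditions on any finite subgraph containing $0$ and $x$ satisfies $\E\|\langle\sigma_0\sigma_x^*\rangle\|^2\le\varrho_\beta(|x|_\infty)$.
\end{remark}

\section{Discussion}

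The recursion \eqref{eq:recursion} says that an information of size $J$ is halved after a number of scales proportional to $J$. This is the behaviour suggested by Polyakov's perturbative calculation, in which the stiffness decreases by a constant at each scale. The constants in \eqref{eq:upper} and \eqref{eq:lower} do not agree, and we do not determine the leading coefficient of the logarithm of the correlation length.

Semisimplicity enters Theorem \ref{thm:info} through \eqref{eq:casimir}, which writes every direction as a sum of brackets. For $U(1)$ the brackets vanish and the argument gives nothing, as one would expect in the presence of a Kosterlitz--Thouless phase. Theorem \ref{thm:decay} also makes no assertion about $G$-invariant observables, which may detect an additional discrete symmetry.

Finally, the proof relies on the Bayesian structure: the prior is a product measure and the scores are centred given the spins. It does not apply to the ferromagnet without disorder, and we make no claim about that model.

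\section{Proofs}

\subsection{Proof of Theorem \ref{thm:info}: loss of information}

We first record that $g\mapsto q(\cdot|s,gs')$ is continuously differentiable from $G$ into $L^1(\nu)$. Indeed, its square root is Lipschitz into $L^2(\nu)$ by Condition \ref{cond}(ii). By Cauchy--Schwarz, the pointwise continuous derivatives $2\sqrt q\,\nabla\sqrt q$ are then uniformly integrable and tight along any convergent sequence in $G$, so Vitali's theorem applies. The derivative in a direction $A$ has $L^1$-norm at most $\sqrt I|A|$, uniformly in $s,s'$. This shows that the scores are centred, and it justifies the differentiations below.

Both identities in the next lemma come from absorbing a shift in the prior.

\begin{lemma}\label{lem:shift}
Let $D$ be a block, $b\in M^{\partial D}$, and let $F$ be a bounded measurable function of $Y_D$.
\begin{enumerate}
\item[(i)] For $u:V(D)\to\g$,
\[
\frac{d}{dt}\Big|_{t=0}\E^{e^{tu}b}[F]=\E^b[F\,S_D(\nabla u)].
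\]
\item[(ii)] Let $B\subset D$ be a block, and let $\varphi:V(D)\to\R$ equal $1$ on $V(B)$ and $0$ on $\partial D$. Then for $T\in\g$ and $a\in\g^{E(B)}$,
\begin{equation}\label{eq:ward}
\E^b\big[F\,S_B([T,a])\big]=\E^b\big[F\,S_B(a)\,S_D(T\nabla\varphi)\big].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Substitute $e^{tu_x}\theta_x$ for each interior spin $\theta_x$, which preserves the prior. By Condition \ref{cond}(i),
\[
\E^{e^{tu}b}[F]=\iint F\prod_{e=(x,y)\in E(D)}q\big(Y_e|\theta_x,e^{-tu_x}e^{tu_y}\theta_y\big)\,d\nu\,d\pi ,
\]
where $\theta_{\partial D}=b$ and the integrals run over $Y_D$ and the interior spins. Now differentiate at $t=0$.

(ii) Make the same substitution with $u=\varphi T$ in the integral defining $\E^b[F\,S_B(a)]$. The boundary condition is unchanged. Both ends of each edge of $B$ are rotated by $g=e^{tT}$. By Condition \ref{cond}(i), evaluating $S_e(A)$ at the rotated spins gives $S_e(\Ad_{g^{-1}}A)$ at the original spins. Thus, for every $t$,
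\[
\E^b[F\,S_B(a)]=\iint F\,S_B\big(\Ad_{e^{-tT}}a\big)\prod_{e=(x,y)\in E(D)}q\big(Y_e|\theta_x,e^{t(\nabla\varphi)_eT}\theta_y\big)\,d\nu\,d\pi .
\]
The factors $q$ belonging to edges of $B$ do not depend on $t$, and $S_B$ is linear. Hence only first derivatives of $q$ are needed to differentiate the right side. Its derivative at $t=0$ vanishes, and $\frac{d}{dt}\big|_{t=0}\Ad_{e^{-tT}}a=-[T,a]$. This is \eqref{eq:ward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:info}]
Write $J=J(\ell)$ and $R=r^2$. Fix a block $D$ of side $R\ell$, a boundary condition $b$, and $a\in\g^{E(D)}$ with $|a|_\infty\le1/(R\ell)$. All expectations in this proof are under $\E^b$. It suffices to bound $\E[F\,S_D(a)]$ over bounded functions $F$ of $Y_D$ with $\E F^2\le1$.

\emph{Block scores.} Partition $D$ into $R^2$ blocks of side $\ell$, and let $\mathcal S$ be the $\sigma$-field generated by the spins on their boundaries. Given $\mathcal S$, the pairs formed by the interior spins and the data of the different blocks are independent. For such a block $B$ and $a'\in\g^{E(B)}$, set
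\[
H_B(a')=\E[S_B(a')\,|\,\theta_{\partial B},Y_B].
\]
Given $\mathcal S$, these variables are centred and independent for different blocks. By the definition of $J$,
\begin{equation}\label{eq:Hvar}
\E[H_B(a')^2\,|\,\mathcal S]\le J\ell^2|a'|_\infty^2 .
\end{equation}
Conditioning on $\mathcal S$ and $Y_D$ shows that, for $B\ne B'$,
\begin{equation}\label{eq:project}
\E[F\,S_B(a')]=\E[F\,H_B(a')],\qquad
\E[F\,S_B(a')S_{B'}(a'')]=\E[F\,H_B(a')H_{B'}(a'')].
\end{equation}
Fields defined on $E(D)$ are restricted to the relevant block without change of notation.

\emph{The boundary layer.} Call $B$ a bulk block if its centre $c_B$ is at distance at least $r\ell$ from $\partial D$. There are at most $4rR$ other blocks. By \eqref{eq:Hvar}, \eqref{eq:project} and orthogonality,
\begin{equation}\label{eq:layer}
\Big|\sum_{B\text{ not bulk}}\E[F\,S_B(a)]\Big|\le\big(4rR\cdot JR^{-2}\big)^{1/2}=2\sqrt{J/r}.
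\end{equation}

\emph{The least favourable direction.} For a bulk block $B$ define
\[
\varphi_B(x)=\Big(1-\frac{\log_+(|x-c_B|_\infty/\ell)}{\log r}\Big)_+ .
\]
This function equals $1$ on $V(B)$ and $0$ on $\partial D$. There are at most $8j$ blocks whose centre is at distance $j\ell$ from $c_B$ in the norm $|\cdot|_\infty$. On such a block, $|\nabla\varphi_B|\le2/(j\ell\log r)$ if $1\le j\le r$, and $\nabla\varphi_B=0$ if $j>r$. Therefore
\begin{equation}\label{eq:capacity}
\sum_{B'\ne B}\ell^2\max_{E(B')}|\nabla\varphi_B|^2\le\frac{32(1+\log r)}{(\log r)^2}\le\frac{64}{\log r}.
\end{equation}

\emph{The bulk.} By \eqref{eq:casimir}, $a=\sum_i[T_i,a^i]$ with $a^i=[a,T_i]$ and $|a^i|_\infty\le|a|_\infty$. Apply \eqref{eq:ward} with $\varphi_B$, $T_i$ and $a^i$ in each bulk block. Since $\nabla\varphi_B=0$ on $E(B)$, \eqref{eq:project} gives
\[
\sum_{B\text{ bulk}}\E[F\,S_B(a)]=\sum_i\E[F\,W_i],\qquad
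W_i=\sum_{B\text{ bulk}}\ \sum_{B'\ne B}H_B(a^i)\,H_{B'}(T_i\nabla\varphi_B).
\]
Two terms of $W_i$ are orthogonal given $\mathcal S$ unless they involve the same unordered pair of blocks, because otherwise some block occurs exactly once in their product. Each unordered pair occurs at most twice. By conditional independence, \eqref{eq:Hvar} and \eqref{eq:capacity},
\[
\E W_i^2\le2\sum_{B\text{ bulk}}\frac J{R^2}\cdot\frac{64J}{\log r}\le\frac{128J^2}{\log r}.
\]
Together with \eqref{eq:layer}, this yields
\[
\sqrt{J(R\ell)}\le2\sqrt{J/r}+\dim G\cdot J\sqrt{128/\log r},
\]
and \eqref{eq:recursion} follows on squaring.

\emph{Iteration.} Let $C_*=256(\dim G)^2$ and $j_k=2^{1-k}I$. Put $\ell_0=1$ and $\ell_{k+1}=r_k^2\ell_k$, where $r_k=\lceil32e^{4C_*j_k}\rceil$. We have $J(\ell_0)\le j_0$. By \eqref{eq:recursion}, $J(\ell_k)\le j_k$ implies $J(\ell_{k+1})\le j_k/4+j_k/4=j_{k+1}$. Since $\log r_k\le4C_*j_k+4$, we have $\log\ell_k\le32C_*I+8k$. Take the first $k$ with $j_k\le\eps$.
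\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}: exponential decay}

The universal cover of $G$ is compact, has the same Lie algebra and acts on $M$ through $G$. We may therefore assume that $G$ is simply connected. The proof uses Lemmas \ref{lem:loops} and \ref{lem:erasure} below.

\emph{Insensitivity to boundary rotations.} Let $B$ be a block of side $\ell$ and $u:V(B)\to\g$. Apply Lemma \ref{lem:shift}(i) at each boundary condition $e^{tu}b$, $0\le t\le1$, with $0\le F\le1$. The definition of $J$ gives
\begin{equation}\label{eq:tv}
d_{TV}\big(P_B^{e^ub},P_B^b\big)\le\ell\,|\nabla u|_\infty\sqrt{J(\ell)}\qquad\text{for every }b .
\end{equation}

\emph{Coarse spins.} Let $(g_v:v\in\ell\Z^2)$ be independent and Haar distributed. Fix a Borel map $\Log:G\to\g$ with $\exp\Log g=g$ and $|\Log g|\le\operatorname{diam}G$. For $w=v+\ell\mathbf e_i$ and $x=v+t(w-v)$, $0\le t\le1$, put
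\[
\Gamma_x=g_v\exp\big(t\Log(g_v^{-1}g_w)\big).
\]
This defines $\Gamma$ on the skeleton formed by the boundaries of the blocks with corners in $\ell\Z^2$. In the interior of the block with corner $z$, put $\Gamma_x=g_z$. Multiplying the four coarse spins of a block on the left by $h$ multiplies $\Gamma$ on that block by $h$. Let $(\eta_x)$ be independent with law $\pi$, and independent of $(g_v)$. We realise the spins as $\theta_x=\Gamma_x\eta_x$, which are again independent with law $\pi$.

After rescaling a block to the unit square, $\Gamma$ is a Lipschitz loop on its boundary, with a Lipschitz constant depending only on $G$. Lemma \ref{lem:loops}, \eqref{eq:tv} and the triangle inequality give, for every $\eta$ and any two values $\Gamma,\Gamma'$ of the interpolation,
\begin{equation}\label{eq:dobrushin}
d_{TV}\big(P_B^{\Gamma\eta},P_B^{\Gamma'\eta}\big)\le C\sqrt{J(\ell)} .
\end{equation}
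By Theorem \ref{thm:info}, we can fix $\ell\le e^{C(1+I)}$ so that the right side is at most $\delta=1/(8e)$. We take $\xi=\ell$.

\emph{Comparison with erasures.} Let $k'=\ell\lceil k/\ell\rceil$, $n'=\ell\lfloor n/\ell\rfloor$ and $p=(n'-k')/\ell\ge(n-k)/\ell-2$. If $p\le0$, the asserted bound is trivial, so assume $p\ge1$. Let $D$ be the block with vertex set $\Lambda_{n'}$. Call a block of side $\ell$ \emph{central} if it lies in $\Lambda_{k'}$. We have $\F_n\subset\F_{n'}$, and $\E[\Psi|\F_{n'}]=\E[\Psi|\theta_{\partial D},Y_D]$ by the Markov property.

Let $\eta^*$ be the restriction of $\eta$ to the skeleton and to $\Lambda_{k'}$, and let $O=(g_v:v\in\partial D\cap\ell\Z^2)$. Since $\theta_{\partial D}$ is a function of $(\eta^*,O)$,
\begin{equation}\label{eq:reveal}
\E|\E[\Psi|\F_n]|^2\le\E|\E[\Psi\,|\,\eta^*,O,Y_D]|^2 .
\end{equation}
Condition on $\eta^*$. Then $\Psi$ is a function of the coarse spins. Given the coarse spins, the data $Y_B$ of the blocks in $D$ are independent. By the invariance of $q$ and $\pi$, the law of $Y_B$ depends on the coarse spins only through
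\[
\omega_B=\big(g_z^{-1}g_v:\ v\text{ one of the four coarse vertices of }B\big),
\]
where $z$ is the corner of $B$. For a non-central block this law is $P_B^{\Gamma\eta}$, so \eqref{eq:dobrushin} applies.

Declare the central blocks open, and the other blocks of $D$ open with probability $\delta$, independently of each other and of everything else. By Lemma \ref{lem:erasure}, the right side of \eqref{eq:reveal} is at most $\E|\E[\Psi|\mathcal G]|^2$. Here $\mathcal G$ is generated by $\eta^*$, $O$, the set of open blocks, and $\omega_B$ for $B$ open.

\emph{Percolation.} Let $\mathcal C$ consist of the coarse vertices in $\Lambda_{k'}$ and those joined to them by a chain of open blocks, in which consecutive blocks share a vertex. Each open block has either all or none of its coarse vertices in $\mathcal C$. Suppose that $\mathcal C$ does not meet $\partial D$. Multiplying $(g_v:v\in\mathcal C)$ on the left by $h\in G$ preserves the law of the coarse spins and all the variables generating $\mathcal G$, and it replaces $\Psi(\theta)$ by $\Psi(h\theta)$. Averaging over $h$ gives $\E[\Psi|\mathcal G]=0$ on this event. The open blocks are independent of $\Psi$, so Jensen's inequality yields
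\[
\E|\E[\Psi|\mathcal G]|^2\le\Pr(\mathcal C\cap\partial D\ne\emptyset)\ \E|\Psi|^2 .
\]
If $\mathcal C$ meets $\partial D$, there is a chain of $p$ distinct open non-central blocks whose first member touches $\Lambda_{k'}$. There are $8k'/\ell+4$ choices for the first block and at most $8$ for each later one. The probability is thus at most
\[
(8k'/\ell+4)\,8^{p-1}\delta^p\le(k/\ell+2)\,e^{-p}\le(k/\ell+2)\,e^{2-(n-k)/\ell}.\qquad\qed
\]

\subsection{Auxiliary results}

\begin{lemma}\label{lem:loops}
Let $G$ be a compact, connected and simply connected Lie group, and let $L_0>0$. There is $C=C(G,L_0)$ such that every $L_0$-Lipschitz map $\Gamma:\partial[0,1]^2\to G$ is a pointwise product of at most $C$ maps $\exp(u_i)$, where each $u_i:[0,1]^2\to\g$ is $C$-Lipschitz.
\end{lemma}

\begin{proof}
Choose $\eps>0$ so that the logarithm is smooth on the ball of radius $2\eps$ about the identity. If two Lipschitz loops $\Gamma,\Gamma'$ are uniformly within $\eps$, then $\Gamma=\exp(u)\Gamma'$, where the Lipschitz constant of $u$ is at most a multiple of the sum of theirs. The map $u$ extends to the square, coordinate by coordinate, with a comparable Lipschitz constant.

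Every loop is homotopic to the constant loop at the identity, and continuous loops are uniform limits of Lipschitz loops. Each Lipschitz loop is therefore joined to the constant loop by a finite chain of Lipschitz loops with consecutive distances below $\eps$. This gives the representation for each fixed $\Gamma$. By Arzel\`a--Ascoli, all $L_0$-Lipschitz loops lie within $\eps$ of finitely many of them, so the constant can be chosen uniformly.
\end{proof}

The next lemma is a variance form of the comparison theorem in \cite{PW}. The contraction inequality in its proof is classical; see \cite{Cohen}.

\begin{lemma}\label{lem:erasure}
Let $\Xi$ be a random element, and let $O,\omega_1,\dots,\omega_p$ be functions of $\Xi$. Given $\Xi$, let $Y_1,\dots,Y_p$ be independent with laws $K_i(\cdot|\omega_i)$, all spaces being standard Borel. Suppose that $d_{TV}(K_i(\cdot|\omega),K_i(\cdot|\omega'))\le\delta_i\le1$ for all $\omega,\omega'$. Let $\tilde Y_i$ equal $\omega_i$ with probability $\delta_i$ and an erasure symbol otherwise, using independent coins. Then for every square integrable function $\Psi$ of $\Xi$,
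\[
\E|\E[\Psi|O,Y_1,\dots,Y_p]|^2\le\E|\E[\Psi|O,\tilde Y_1,\dots,\tilde Y_p]|^2 .
\]
\end{lemma}

\begin{proof}
We may take $\Psi$ real. We first show that, whatever the law of $\omega_i$,
\begin{equation}\label{eq:sdpi}
\Var\big(\E[\phi(\omega_i)|Y_i]\big)\le\delta_i\Var\phi(\omega_i).
\end{equation}
The operator $\mathsf T\phi=\E[\E[\phi(\omega_i)|Y_i]\,|\,\omega_i]$ is self-adjoint and nonnegative on $L^2$, preserves the mean, and satisfies $\osc\mathsf T\phi\le\delta_i\osc\phi$. Let $\phi$ be bounded and centred with unit variance. Jensen's inequality for its spectral measure gives
\[
\langle\phi,\mathsf T\phi\rangle^k\le\langle\phi,\mathsf T^k\phi\rangle\le\delta_i^k\osc\phi .
\]
Taking $k$th roots and letting $k\to\infty$ proves \eqref{eq:sdpi} for bounded $\phi$, and hence for all $\phi\in L^2$.

Now replace $Y_i$ by $\tilde Y_i$ one index at a time. Let $\mathcal H$ be generated by $O$ and the other $p-1$ current observations, and put $\phi=\E[\Psi|\mathcal H,\omega_i]$. Given $(\Xi,\mathcal H)$, the law of $Y_i$ is still $K_i(\cdot|\omega_i)$. By \eqref{eq:sdpi}, applied conditionally on $\mathcal H$, observing $Y_i$ increases $\E|\E[\Psi|\mathcal H]|^2$ by at most $\delta_i\E\Var(\phi|\mathcal H)$. Observing $\tilde Y_i$ increases it by exactly that amount.
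\end{proof}

\subsection{Proof of Theorem \ref{thm:glass}: spin glasses}

In model \eqref{eq:model}, $q(y|s,s')$ is proportional to $\exp(\beta\re\tr(sy(s')^*))$, which is smooth, positive and invariant. The Fisher information in direction $A$ equals $-\beta\,\E\re\tr(Z_eA^2)\le\beta\|A\|^2$, so Condition \ref{cond} holds with $I\le C\beta$. Irreducibility gives $\int g\,dg=0$. Theorem \ref{thm:decay} with $k=0$, applied to the entries of $\theta_0$, proves \eqref{eq:upper}, since $2e^2<15$.

For \eqref{eq:lower} we construct an estimator. We use that the law of $Z_e$ is conjugation invariant. Moreover $\re\tr z=m-\|z-1\|^2/2$, and comparing two Gaussian integrals on $G$ gives
\begin{equation}\label{eq:noise}
\E\exp\big(\beta\|Z_e-1\|^2/4\big)\le C,\qquad\beta\ge1 .
\end{equation}

\paragraph{Block averages.} Define the mean of four elements of $G$ as follows. If their diameter is below a small constant, it is the point of $G$ nearest to their arithmetic average. Otherwise it is the first element. The mean commutes with left and right multiplication, is smooth near the diagonal, and differs from the arithmetic average by at most $C$ times the squared diameter.

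Put $Y_{yx}=Y_{xy}^{-1}$, write $Y(\gamma)$ for the ordered product along a path $\gamma$, and do the same for $Z$. Let $\square_v=2v+\{0,1\}^2$. For $x\in\square_v$, fix a path $\gamma_x$ in $\square_v$ from $2v$ to $x$, chosen in the same way for all $v$, and let $U_x=Y(\gamma_x)$. For $\mathbf e\in\{\mathbf e_1,\mathbf e_2\}$ set
\begin{gather*}
\theta'_v=\mean_{x\in\square_v}\big(\theta_xU_x^{-1}\big),\qquad
Y'_{v,v+\mathbf e}=\mean_{x\in\square_v}\big(U_xY_{x,x+\mathbf e}Y_{x+\mathbf e,x+2\mathbf e}U_{x+2\mathbf e}^{-1}\big),\\
Z'_{v,v+\mathbf e}=\theta'_v\,Y'_{v,v+\mathbf e}\,(\theta'_{v+\mathbf e})^{-1}.
\end{gather*}
Let $\mu_v=\mean_{x\in\square_v}Z(\gamma_x)^{-1}$. Substituting \eqref{eq:model} gives
\begin{gather}
\theta_xU_x^{-1}=Z(\gamma_x)^{-1}\theta_{2v},\qquad\theta'_v=\mu_v\theta_{2v},\label{eq:frames}\\
Z'_{v,v+\mathbf e}=\mu_v\,\mean_{x\in\square_v}\big(Z(\gamma_x)Z_{x,x+\mathbf e}Z_{x+\mathbf e,x+2\mathbf e}Z(\gamma_{x+2\mathbf e})^{-1}\big)\,\mu_{v+\mathbf e}^{-1}.\notag
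\end{gather}
Thus $Z'_{v,v+\mathbf e}$ is a function of $Z$ on the ten edges inside $\square_v\cup\square_{v+\mathbf e}$, and it is equivariant under simultaneous conjugation.

Suppose that $Z=\exp A$ on these edges, with $|A|_\infty\le\eps$ for a small $\eps$. The contributions of the paths $\gamma_x$ cancel to first order, so
\[
Z'=\exp\big(LA+Q(A)\big),\qquad
(LA)_{v,v+\mathbf e}=\frac14\sum_{x\in\square_v}\big(A_{x,x+\mathbf e}+A_{x+\mathbf e,x+2\mathbf e}\big),
\]
where $Q$ is smooth and $|Q(A)|\le C|A|_\infty^2$.

Iterating, we obtain $\theta^j,Y^j,Z^j,U^j$ at each level $j\ge0$. The level-$j$ \emph{cell} of $v$ is $2^jv+\{0,\dots,2^j-1\}^2$. The fields $Y^j$ and $U^j$ are functions of $Y$, and $\theta^j_v$ is a function of $Y$ and the spins in the cell of $v$. The quantity $(L^hA)_e$ is the average, over the starting points in a level-$h$ cell, of the sums of $A$ along straight segments of length $2^h$. Hence
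\begin{equation}\label{eq:weights}
(L^hA)_e=\sum_{f\parallel e}w_fA_f,\qquad0\le w_f\le2^{-h},\qquad\sum_fw_f=2^h,\qquad\sum_fw_f^2\le1 .
\end{equation}

\paragraph{A truncated recursion.} Let $A^0_e=\log Z_e$ if $Z_e\in\exp\{|A|\le\eps\}$, and $A^0_e=0$ otherwise. Define
\[
A^{j+1}=LA^j+Q^{j+1},
\]
where $Q^{j+1}_e=Q(A^j)_e$ if all ten inputs have norm at most $\eps$, and $Q^{j+1}_e=0$ otherwise.

Call an integrable $\g$-valued field $X$ \emph{local at level $j$} if each $X_{vw}$ is a conjugation equivariant function of the original noise on the edges inside the union of the level-$j$ cells of $v$ and $w$. The fields $A^j$, $Q^j$ and $LA^{j-1}$ have this property. A local field is centred, because $\g$ has no nonzero $\Ad$-invariant vector. Its restrictions to vertex-disjoint sets of edges are independent.

The edges of a given direction split into two classes of pairwise vertex-disjoint edges. By Cauchy--Schwarz and \eqref{eq:weights}, a local field $X$ and a unit vector $T\in\g$ therefore satisfy the implication
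\begin{equation}\label{eq:mgf}
\begin{split}
&\E e^{t\langle T,X_f\rangle}\le e^{vt^2}\ \text{ for all }f\text{ and }|t|\le t_0\\
&\qquad\Longrightarrow\quad\E e^{\lambda\langle T,(L^hX)_e\rangle}\le e^{2v\lambda^2}\ \text{ for }|\lambda|\le2^{h-1}t_0 .
\end{split}
\end{equation}

\begin{lemma}\label{lem:subg}
There are $\eps,C_1,c,\beta_0>0$ such that, with $\kappa^2=C_1/\beta$, for all $\beta\ge\beta_0$, $j\le c\beta$, edges $e$ and unit vectors $T\in\g$,
\begin{equation}\label{eq:subg}
\E e^{\lambda\langle T,A^j_e\rangle}\le e^{\kappa^2\lambda^2}\qquad\text{for }|\lambda|\le\eps/\kappa^2 .
\end{equation}
\end{lemma}

\begin{proof}
The parameters are chosen in the order $\eps,C_1,c,\beta_0$, with $\eps\le1/4$ and $C_1\ge1$. The constants $C,c_1$ below depend on none of them, and $C_\eps$ depends in addition only on $\eps$. By \eqref{eq:noise}, the field $A^0$ satisfies the hypothesis of \eqref{eq:mgf} with $v=C/\beta$ and $t_0=\infty$. This proves the case $j=0$.

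Suppose that \eqref{eq:subg} holds at all levels $i<j$. For $\beta$ large we have $\kappa\le\eps$, so that $\lambda=\pm1/\kappa$ is allowed. Chernoff's bound then gives, for $i<j$,
\begin{equation}\label{eq:tails}
\Pr(|A^i_e|>t)\le Ce^{-t^2/(C\kappa^2)}\quad(t\le\eps),\qquad
\E\big[|A^i_e|^pe^{|A^i_e|}\big]\le C\kappa^p\quad(0\le p\le6).
\end{equation}
Because of the truncation, $\Pr(|Q^{i+1}_e|>t)\le Ce^{-t/(C\kappa^2)}$ for all $t>0$. Since $Q^{i+1}_e$ is centred, it follows that
\begin{equation}\label{eq:Qmgf}
\E e^{t\langle T,Q^{i+1}_e\rangle}\le e^{C\kappa^4t^2}\qquad\text{for }|t|\le c_1/\kappa^2 .
\end{equation}

\emph{Second and third moments.} For $i<j$, let $\Sigma^i$ and $\Theta^i$ be the arrays with entries $\E[A^i_e\otimes A^i_f]$ and $\E[A^i_e\otimes A^i_f\otimes A^i_{f'}]$. An entry vanishes unless its edges form a connected set. The same is true for the corresponding moments of $LA^i$. If an array with $p\in\{2,3\}$ indices has this support property and entries bounded by $\tau$, then \eqref{eq:weights} shows that its image under $(L^h)^{\otimes p}$ has entries bounded by
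\begin{equation}\label{eq:contract}
C\tau\,2^h\,2^{-(p-1)h}.
\end{equation}

By \eqref{eq:tails}, the entries of $\Theta^{i+1}-L^{\otimes3}\Theta^i$ are at most $C\kappa^4$, and those of $\Theta^0$ are at most $C\kappa^3$. Summing over the levels with \eqref{eq:contract} for $p=3$, we find that the entries of $\Theta^i$ are at most $C(2^{-i}\kappa^3+\kappa^4)$.

Next, $Q^{i+1}_e$ is a fixed quadratic function of its ten inputs, up to an error bounded by $C_\eps$ times the cube of their largest norm. The entries of $\Sigma^{i+1}-L^{\otimes2}\Sigma^i$ are therefore bounded by a multiple of the largest entry of $\Theta^i$, plus $C_\eps\kappa^4$. Summing with \eqref{eq:contract} for $p=2$ gives
\begin{equation}\label{eq:variance}
\E|A^i_e|^2\le\bar v:=C/\beta+C\kappa^3+C_\eps\,j\kappa^4,\qquad i<j .
\end{equation}

\emph{The exponential moment.} Let $h_0=\lceil\log_2\beta\rceil$ and $h=\min(j,h_0)$, and write
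\[
A^j=L^hA^{j-h}+\sum_{r=0}^{h-1}L^rQ^{j-r}.
\]
Apply H\"older's inequality with weight $1/2$ on the first term and weights $\alpha_r=1/(4h_0)+2^{-r-3}$ on the others. These weights sum to at most one. Fix $|\lambda|\le\eps/\kappa^2$.

Choose $\eps\le c_1/16$, so that $|\lambda|/\alpha_r\le2^{r-1}c_1/\kappa^2$. By \eqref{eq:Qmgf} and \eqref{eq:mgf}, the terms $L^rQ^{j-r}$ contribute at most $C\kappa^4\lambda^2\sum_r\alpha_r^{-1}\le Ch_0^2\kappa^4\lambda^2$ to the logarithm of the expectation.

If $h=j$, the first term contributes at most $C\lambda^2/\beta$. Otherwise $h=h_0$. In that case Taylor's formula, \eqref{eq:tails} and \eqref{eq:variance} give the hypothesis of \eqref{eq:mgf} for $A^{j-h}$, with $v=C\bar v$ and $t_0=1$. Since $2|\lambda|\le\beta/2\le2^{h_0-1}$, the first term contributes at most $C\bar v\lambda^2$. Altogether,
\[
\log\E e^{\lambda\langle T,A^j_e\rangle}\le\big(C/\beta+C\kappa^3+C_\eps\,j\kappa^4+Ch_0^2\kappa^4\big)\lambda^2 .
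\]
Take $C_1\ge4C$, then $c\le1/(4C_\eps C_1)$, and then $\beta_0$ large. Each of the four terms in the bracket is now at most $\kappa^2/4$, which completes the induction.
\end{proof}

\paragraph{Removing the truncation.} From now on $\eps$ and $C_1$ are fixed, and we absorb them into the constants. Let $k=\lfloor c\beta\rfloor$, and let $e$ be an edge at a level $j\le k$. We have $Z^j_e=\exp A^j_e$ unless the truncation acts at one of at most $C4^k$ edges below $e$. By \eqref{eq:noise} and \eqref{eq:tails}, this has probability at most $C4^ke^{-\beta/C}$. After decreasing $c$, this probability is at most $C/\beta$. Hence
\begin{equation}\label{eq:small}
\E\|Z^j_e-1\|^2\le C/\beta,\qquad j\le k .
\end{equation}

For $x$ in the level-$k$ cell of the origin, let $x_j$ be the level-$j$ vertex whose cell contains $x$. Define
\[
\tau_x=(U^0_{x_0})^{-1}\cdots(U^{k-1}_{x_{k-1}})^{-1},\qquad
W_0=4^{-k}\sum_x\theta_x\tau_x(\theta^k_0)^{-1}.
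\]
Each $\tau_x$ is a function of $Y$. By \eqref{eq:frames}, $W_0$ is a conjugation equivariant function of the noise inside that cell. Its operator norm is at most one.

In the sum defining $W_0$, replace the arithmetic averages by means, one level at a time. After $k$ steps the result is the identity. By \eqref{eq:frames} and \eqref{eq:small}, each step causes an expected error of at most $C/\beta$. Thus $\E\|W_0-1\|\le Ck/\beta\le Cc$.

For $i\ge1$ let $W_i=Z^k_{(i-1)\mathbf e_1,i\mathbf e_1}$, and for $i\ge0$ put $\Delta_i=W_i-1$. Decreasing $c$ and increasing $\beta_0$ once more, we may assume that
\[
\E\|\Delta_i\|_{\rm op}^2\le20^{-2},\qquad i\ge0 .
\]

\paragraph{Long distances.} The variables $(W_j)_{j<i}$ are independent of $(W_j)_{j>i}$, as they involve disjoint cells. Separating even and odd indices and using Cauchy--Schwarz, the expectation of a product of $r$ consecutive $\Delta_j$ has operator norm at most $20^{-r}$. By conjugation invariance and Schur's lemma, $\E[W_0\cdots W_i]$ is a scalar $a_i$ times the identity. Put $a_{-1}=a_{-2}=1$. Expanding from the right, with empty products equal to one,
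\[
W_0\cdots W_i=W_0\cdots W_{i-1}+\sum_{r=1}^{i+1}(W_0\cdots W_{i-r-1})\,\Delta_{i-r+1}\cdots\Delta_i .
\]
Therefore $|a_i-a_{i-1}|\le\sum_{r=1}^{i+1}20^{-r}|a_{i-r-1}|$. Since $\sum_{r\ge1}18^{-r}<1/10$, induction gives $|a_i|\ge0.9\,|a_{i-1}|$, and so $|a_i|\ge0.9^{\,i+1}$.

Finally, let $N=\lceil n2^{-k}\rceil+1$ and
\[
\hat\theta=\theta^k_{N\mathbf e_1}\big(Y^k_{0,\mathbf e_1}\cdots Y^k_{(N-1)\mathbf e_1,N\mathbf e_1}\big)^{-1}.
\]
Then $\theta^k_0\hat\theta^{-1}=W_1\cdots W_N$. For each $x$ in the level-$k$ cell of the origin, the unitary matrix $\tau_x\hat\theta^{-1}$ is a function of $Y$ and of spins at distance at least $n$ from $x$. By Cauchy--Schwarz and translation invariance,
\[
m|a_N|=\Big|4^{-k}\sum_x\E\tr\big(\theta_x\tau_x\hat\theta^{-1}\big)\Big|\le\sqrt{m\,\varrho_\beta(n)} .
\]
Hence $\varrho_\beta(n)\ge m\,(0.81)^{n2^{-k}+3}\ge\frac m2\exp(-n2^{-k})$. As $k=\lfloor c\beta\rfloor$, this is \eqref{eq:lower} with a smaller $c$. \qed

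\end{document}
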